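\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\title[Residue currents and spectral synthesis]{Residue currents and spectral synthesis for differential-difference equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ok}{\mathcal{O}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\T}{\mathscr{T}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\debar}{\bar{\partial}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
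\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}

\begin{abstract}
We prove that every smooth solution of a homogeneous system of linear differential-difference equations with constant coefficients in $\R^n$ is a limit of exponential-polynomial solutions. Nothing is assumed about the number of equations, the shifts, the coefficients, or the characteristic variety. The same holds for entire functions and complex shifts. We also determine the closure of the range of a finite system, and show that the range is closed after almost every twist by a character. The proofs combine regularized residue currents with Ax's theorem on the exponential function.
\end{abstract}

\maketitle

\section{Introduction}

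Let $f$ be an exponential polynomial in $\C^n$ with real frequencies, i.e., a finite sum $f(z)=\sum f_a(z)e^{i\langle a,z\rangle}$, where $a\in\R^n$ and the $f_a$ are polynomials. With $D=-i\partial/\partial x$, it is the symbol of the differential-difference operator
\[
f(D)u(x)=\sum_a (f_a(D)u)(x+a).
\]
A solution of $f(D)u=0$ of the form $q(x)e^{i\langle x,w\rangle}$, with $q$ a polynomial and $w\in\C^n$, is called an \emph{exponential solution}; for systems we let $q$ be vector valued. By a theorem of Malgrange, \cite{Mal}, the exponential solutions span a dense subspace of the space of all smooth solutions. One says that \emph{spectral synthesis} holds.

Spectral synthesis also holds for systems of differential equations with constant coefficients, \cite{Ehr}, \cite{Pal}, and for systems of convolution equations in one variable, \cite{Sch}. For $n\geq 2$, Gurevich, \cite{Gur2}, found systems of convolution equations for which it fails. Systems of differential-difference equations lie between these cases, and for them it has, to our knowledge, been known only under additional hypotheses. In this paper we prove it in general.

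\begin{theorem}\label{intro1}
Let $f_{jl}$, $j\in I$, $1\leq l\leq k$, be exponential polynomials with real frequencies, where $I$ is any index set. Every solution $u\in C^\infty(\R^n)^k$ of
\[
f_{j1}(D)u_1+\cdots+f_{jk}(D)u_k=0,\qquad j\in I,
\]
is a limit in $C^\infty(\R^n)^k$ of finite sums of exponential solutions of the same system.
\end{theorem}

This is a special case of Theorem~\ref{main} below. By duality it is a statement about the Paley-Wiener algebra $A$ of Fourier transforms of compactly supported distributions. For $k=1$ it reads as follows.

\begin{theorem}\label{intro2}
Let $\{f_j\}$ be any family of exponential polynomials with real frequencies. A function $\varphi\in A$ is in the closure of the ideal that they generate in $A$ if and only if, at each point of $\C^n$, the germ of $\varphi$ is in the ideal generated by the germs of the $f_j$.
\end{theorem}

\begin{center}
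---
\end{center}

\noindent The closure cannot be omitted, because of small denominators. Let $n=1$, let $\lambda$ be real and irrational, and put
\begin{equation}\label{example}
f_1(z)=e^{2\pi i z}-1,\qquad f_2(z)=\tau e^{2\pi i\lambda z}-1.
\end{equation}
By Baire's theorem there is a $\tau$ on the unit circle such that $f_2$ has no integer zero, while $|f_2(m_j)|\leq m_j^{-j}$ for some integers $m_j\to\infty$. Then $f_1$ and $f_2$ have no common zero. Still $f_1h_1+f_2h_2=1$ has no solution in $A$, since $h_2$ must have polynomial growth on $\R$. Our next result, a special case of Theorem~\ref{generic}, says that such behavior is always exceptional.

\begin{theorem}\label{intro3}
Let $f$ be a finite matrix of exponential polynomials with frequencies in a finitely generated group $\Gamma$ that spans $\R^n$. For $\tau\in\Hom(\Gamma,\C^*)$, let $f^\tau$ be obtained by multiplying each $e^{i\langle a,z\rangle}$ by $\tau(a)$. For almost every $\tau$, the system $f^\tau(D)u=v$ has a smooth solution for every smooth $v$ that satisfies the formal compatibility conditions.
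\end{theorem}

\begin{center}
---
\end{center}

\noindent We now describe earlier work. Berenstein-Taylor, \cite{BT}, extended the fundamental principle of Ehrenpreis and Palamodov to convolution systems that are slowly decreasing, a condition that excludes small denominators. Exponential polynomials in two variables were studied by Gurevich, \cite{Gur1}, and by Berenstein-Taylor-Yger, \cite{BTY}. The latter expand the solutions in series for two equations with commensurable shifts and discrete zero set. Berenstein-Yger, \cite{BY86}, \cite{BY95}, treated several classes of ideals in higher dimensions, under hypotheses on the frequencies and on the zero set. Division problems with bounds of this kind were one of the reasons for constructing residue currents by analytic continuation, see \cite{BGY}. Closest to our results is the work of Matsubara-Heo, \cite{MH}. He uses residue currents to prove solvability and spectral synthesis for systems with commensurate time lags, where all shifts are integer multiples of one vector. We do not address Ehrenpreis' conjecture on exponential polynomials with algebraic data, see \cite{Y}, which asks for the absence of small denominators.

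Our starting point is the pair of currents $U^g$ and $R^g$ associated with a tuple $g$ of holomorphic functions in \cite{PTY} and \cite{And}, with the smooth regularizations used by L\"ark\"ang and Samuelsson Kalm in \cite{LS}. They prove that, for complete intersections, products of these regularizations converge however the parameters tend to zero. Among the applications that motivate their calculus are division formulas and the fundamental principle, cf.\ \cite{BP}. There are two obstacles to using it for Theorem~\ref{intro1}. The symbols need not define a complete intersection, and \eqref{example} shows that the currents need not have the right growth at infinity.

We avoid both obstacles by never forming the currents of the given system. For any $g$, the currents $U^g$ and $R^g$ have the right growth once they are multiplied by a fixed power of a Jacobian minor of $g$. The residue then becomes a measure, and it splits into a convergent sum over the components of the zero set (Proposition~\ref{residue}). This says something only at generic points, so we apply it to one prime ideal of exponential polynomials at a time. By Ax's theorem, \cite{Ax}, either such a prime ideal is generically a transversal complete intersection, or its generic zeros lie in a countable family of parallel hyperplanes (Lemma~\ref{axlemma}). Small denominators occur only in the second case. There the splitting of the residue reduces the problem to a single hyperplane, where induction on $n$ applies.

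\smallskip

Section~\ref{formulation} contains the definitions and the general statements. There the main theorem is reduced to a density theorem and a division theorem, which are proved in Sections \ref{proofdense} and \ref{proofdiv}. The result on almost every twist is proved in Section~\ref{proofgeneric}.

\section{Formulation of the general results}\label{formulation}

Let $\K$ be $\R$ or $\C$, and write $\langle a,z\rangle=\sum a_jz_j$. We put
\begin{align*}
\F&=C^\infty(\R^n), & p(z)&=|\mathrm{Im}\,z|+\log(2+|z|^2), &&\text{if }\K=\R,\\
\F&=\Ok(\C^n), & p(z)&=1+|z|, &&\text{if }\K=\C.
\end{align*}
The letter $C$ denotes constants that may change from line to line. The weight $p$ is plurisubharmonic, $p\geq\log 2$, $e^{-Cp}$ is integrable for large $C$, and $p(z')\leq Cp(z)$ when $|z-z'|\leq 1$.

Let $A$ be the algebra of entire functions $\varphi$ such that $|\varphi|\leq e^{Cp}$ for some $C$. The Fourier-Laplace transform $\mu\mapsto\mu(e^{i\langle\cdot,z\rangle})$ identifies the dual of $\F$ with $A$, and we write $\varphi.u$ for the pairing. Each $\varphi\in A$ defines a convolution operator $\varphi(D)$ on $\F$, and $(\psi\varphi).u=\psi.(\varphi(D)u)$. We give $A$ the weak topology of this pairing. Since $\F$ is reflexive, the strong topology has the same closed subspaces. Multiplication by a fixed element is continuous, so if $J$ is a closed ideal and $h\in A$, then $(J:h)=\{\varphi;\ h\varphi\in J\}$ is a closed ideal. If $\sup e^{-Cp}|\varphi_j|\to0$ for some $C$, then $\varphi_j\to 0$ in $A$.

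\begin{definition}
Let $E$ be the ring of exponential polynomials with frequencies in $\K^n$. A \emph{linear factor} is a function $\ell(z)=\langle a,z\rangle-\gamma$ with $0\neq a\in\K^n$ and $\gamma\in\C$. Let $S$ be the multiplicative set generated by the linear factors and the non-zero constants. We let $B$ be the ring of entire functions of the form $f/q$ with $f\in E$ and $q\in S$.
\end{definition}

Rings of this type appear in \cite{GL} and \cite{MH}; see also \cite{BD}. If $\varphi\in A$ and $\varphi/\ell$ is entire, then $\varphi/\ell\in A$ by the maximum principle. Hence $E\subseteq B\subseteq A$.

All these notions are invariant under linear changes of coordinates over $\K$, so a given linear factor may be assumed to be $\ell=z_1-\gamma$. Let $A'$ and $B'$ be the corresponding rings in the variables $z_2,\ldots,z_n$; in zero variables all our rings are $\C$. Restriction to $\{\ell=0\}$ gives
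\begin{equation}\label{restrict}
A/\ell A\simeq A',\qquad B/\ell B\simeq B'.
\end{equation}
To see that $B$ restricts into $B'$, write $q=\ell^jq_1$, where $\ell$ does not divide $q_1$, and note that $f/q=(\partial^jf/\partial z_1^j)/(j!\,q_1)$ on $\{\ell=0\}$. The inclusion $A'\subseteq A$ is continuous, being the transpose of $u\mapsto u(0,\cdot)$.

Let $M$ be a $B$-submodule of $B^k$, not necessarily finitely generated. We say that $u\in\F^k$ is a \emph{solution} of $M$ if $\sum_l f_l(D)u_l=0$ for all $f\in M$. Equivalently, $u$ is annihilated by the $A$-module $MA$ generated by $M$. Let $\Ok_z$ be the ring of holomorphic germs at $z$, and put
\[
M_{loc}=\{\varphi\in A^k;\ \varphi\in M\Ok_z\text{ for all }z\in\C^n\}.
\]

\begin{theorem}\label{main}
For every submodule $M\subseteq B^k$, the closure of $MA$ is $M_{loc}$. The exponential solutions of $M$ span a dense subspace of the space of all solutions in $\F^k$.
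\end{theorem}

The proof has two parts.

\begin{theorem}\label{dense}
If $\fa$ is an ideal of $B$ whose elements have no common zero, then $\fa A$ is dense in $A$.
\end{theorem}

\begin{theorem}\label{division}
Let $w\in\C^n$ and let $\fm=\{f\in B;\ f(w)=0\}$.
\begin{itemize}
\item[(a)] The local ring $B_\fm$ is Noetherian, and both $\Ok_w$ and $A_\fm=A\otimes_BB_\fm$ are flat over $B$.
\item[(b)] If $M\subseteq B^k$ is a submodule and $\varphi\in M_{loc}$, then there is an $F\in B$ such that $F(w)\neq0$ and $F\varphi\in MA$.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
If $u=q(x)e^{i\langle x,w\rangle}$, then $\varphi.u=\sum_l(q_l(-i\partial/\partial z)\varphi_l)(w)$. Every linear functional on $\Ok_w^k$ that depends only on a finite jet is of this form, and $u$ is a solution if and only if the functional vanishes on $M\Ok_w$. By Krull's intersection theorem, $M_{loc}$ is therefore the annihilator of the exponential solutions. In particular it is closed, and it contains $MA$.

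Let $\varphi\in M_{loc}$. The ideal $\fa=\{F\in B;\ F\varphi\in MA\}$ has no common zero by Theorem~\ref{division}, so $1$ is in the closure of $\fa A$ by Theorem~\ref{dense}. Hence $\varphi$ is in the closure of $MA$. Thus a functional that annihilates the exponential solutions annihilates all solutions, and the Hahn-Banach theorem gives the second statement.
\end{proof}

\begin{corollary}\label{range}
Let $f$ be a $k'\times k$-matrix over $B$. The closure of the range of $f(D)\colon\F^k\to\F^{k'}$ is the space of solutions of $M=\{b\in B^{k'};\ bf=0\}$.
\end{corollary}

\begin{proof}
The annihilator of the range is $\{\psi\in A^{k'};\ \psi f=0\}$. It equals $M_{loc}$ since each $\Ok_z$ is flat over $B$, and so it is the closure of $MA$.
\end{proof}

\begin{remark}
The Fourier transform of the characteristic function of a simplex in $\R^n$ with vertices $v_j$ is, up to a constant factor, the divided difference of $e^{it}$ at the points $\langle v_j,z\rangle$. It thus belongs to $B$. So Theorem~\ref{main} also covers conditions of Pompeiu type, saying that $u$ has integral zero over all translates of given polytopes. By regularization, the density statement extends to distribution solutions when $\K=\R$.
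\end{remark}

\subsection{The generic case}

From now on, $\Gamma$ denotes a finitely generated subgroup of $\K^n$ that spans $\K^n$ over $\K$, and $E_\Gamma\subseteq E$ is the subring with frequencies in $\Gamma$. We write $y_a=e^{i\langle a,z\rangle}$. If $\Gamma$ has rank $r$, then $E_\Gamma$ is the coordinate ring of $\C^n\times\Hom(\Gamma,\C^*)$, and so a regular Noetherian domain of dimension $n+r$. The ring $E$ is the directed union of the $E_\Gamma$. Each $\tau\in\Hom(\Gamma,\C^*)\simeq(\C^*)^r$ defines a $\C[z]$-automorphism $f\mapsto f^\tau$ of $E_\Gamma$ by $y_a\mapsto\tau(a)y_a$. It commutes with the $\partial/\partial z_j$.

\begin{theorem}\label{generic}
Let $f$ be a $k'\times k$-matrix over $E_\Gamma$, and let $b$ be a finite matrix whose rows generate the $E_\Gamma$-module of relations between the rows of $f$. For almost every $\tau\in\Hom(\Gamma,\C^*)$ the following holds.
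\begin{itemize}
\item[(a)] If $M$ is generated by the rows of $f^\tau$, then $MA=M_{loc}$.
\item[(b)] For $v\in\F^{k'}$, the system $f^\tau(D)u=v$ has a solution $u\in\F^k$ if and only if $b^\tau(D)v=0$.
\end{itemize}
\end{theorem}

By \eqref{example}, the exceptional set of $\tau$ can be non-empty.

\section{Proof of Theorem \ref{dense}}\label{proofdense}

We begin with the residue currents. Let $\T^q$ be the $A$-module of $(0,q)$-currents in $\C^n$ whose coefficients are finite sums of derivatives of measures $\mu$ with $\int e^{-Cp}d|\mu|<\infty$ for some $C$. A sequence in $\T^q$ is \emph{null} if it has such representations, with fixed $C$ and a fixed finite set of derivatives, in which the integrals tend to $0$. Differentiation, multiplication by an element of $A$, and convolution with a compactly supported distribution preserve $\T=\oplus\T^q$ and its null sequences.

Let $g=(g_1,\ldots,g_c)\in A^c$, and let $\Lambda$ be the exterior algebra on $e_1,\ldots,e_c$, where the $e_j$ anti-commute with the $d\bar z_l$. Let $\delta_g$ be interior multiplication by $g$, and let $\nabla=\delta_g-\debar$. We give $\Lambda^j\otimes\T^q$ the degree $j-q$. The homology of a Koszul complex $(\Lambda\otimes\N,\delta_g)$ is denoted by $H_i(g;\N)$. The next lemma is a version of the method in \cite{Hor1}.

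\begin{lemma}\label{dbar}
The inclusion $(\Lambda\otimes A,\delta_g)\to(\Lambda\otimes\T,\nabla)$ induces an isomorphism on homology. In particular, a $\nabla$-closed $T$ of degree $0$ has a class $[T]\in A/(g)A$ that depends $A$-linearly on $T$. If $T_j$ is a null sequence of such currents, then the $[T_j]$ have representatives that tend to $0$ in $A$.
\end{lemma}

\begin{proof}
The operator $\Box=\debar\debar^*+\debar^*\debar$ acts on coefficients as a multiple of the Laplacian. Cutting off its fundamental solution, we get a compactly supported $\Phi$ with $\Box\Phi=\delta_0-\rho$, where $\rho$ is a test function. If $T\in\T^q$ is $\debar$-closed, then
\[
T=\rho*T+\debar\debar^*(\Phi*T).
\]
The form $\rho*T$ is smooth, $\debar$-closed, and bounded by $e^{Cp}$. Along a null sequence, $\sup e^{-Cp}|\rho*T|\to0$ for a suitable $C$. If $q=0$, then $T=\rho*T\in A$. If $q\geq1$, then by \cite[Theorem 4.4.2]{Hor2} there is a $v$ with $\debar v=\rho*T$ and
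\[
\int|v|^2e^{-Cp}(1+|z|^2)^{-2}\leq\int|\rho*T|^2e^{-Cp}<\infty.
\]
Hence $T\in\debar\T^{q-1}$, and null sequences have null sequences of solutions. So $(\T,\debar)$ is a resolution of $A$, which gives the first statement.

To compute $[T]$, let $j$ be maximal such that $T$ has a component in $\Lambda^j\otimes\T^j$. This component is $\debar$-closed. If $j\geq 1$, write it as $\debar V$ and replace $T$ by $T+\nabla V$. After at most $c$ steps we reach an element of $A$, and each step preserves null sequences.
\end{proof}

Assume that $g\not\equiv0$. Let $s=\sum\bar g_je_j$ and
\[
u=\sum_{j=1}^c\frac{s\wedge(\debar s)^{j-1}}{|g|^{2j}},
\]
so that $\nabla u=1$ where $g\neq0$, see \cite{And}. Let $\chi$ be a smooth function that is $0$ on $[0,1]$ and $1$ on $[2,\infty)$. As in \cite[Section 2]{LS}, we regularize $U^g$ and $R^g$ by
\[
U^\epsilon=\chi(|g|^2/\epsilon)u,\qquad
R^\epsilon=1-\nabla U^\epsilon=1-\chi(|g|^2/\epsilon)+\debar\chi(|g|^2/\epsilon)\wedge u.
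\]
If $R^\epsilon_j$ is the component of $R^\epsilon$ in $\Lambda^j$, then
\begin{equation}\label{pointwise}
|u|\leq e^{Cp}|g|^{1-2c},\qquad |R^\epsilon_j|\leq e^{Cp}\epsilon^{-j}\,\mathbf{1}_{\{|g|^2\leq2\epsilon\}}.
\end{equation}

Now let $c\leq n$. By a \emph{minor} of $g$ we mean a $c\times c$-minor $\Delta$ of the matrix $(\partial g_j/\partial z_l)$. The set $\{g=0,\ \Delta\neq0\}$ is a manifold of codimension $c$, possibly empty. We call its connected components the \emph{sheets} of $(g,\Delta)$. For $c=0$ we put $\Delta=1$, and $\C^n$ is the only sheet. For $W\subseteq\C^n$, let $I(W)$ be the ideal of functions in $A$ that vanish on $W$.

\begin{lemma}\label{sublevel}
Let $\Delta$ be a minor of $g\in A^c$, $c\geq1$. For large $C$ and all $t>0$,
\[
\int_{|g|\leq t}|\Delta|^{2n+2}e^{-Cp}\leq t^{2c}\qquad\text{and}\qquad
\int|\Delta|^{2n+2}|g|^{1-2c}e^{-Cp}<\infty.
\]
\end{lemma}

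\begin{proof}
We may assume that $\Delta$ is the Jacobian determinant of the map $G=(g,z_{c+1},\ldots,z_n)$. Let $\mathbb{B}$ be a unit ball with center $z_0$, and let $L=e^{Cp(z_0)}\geq 1$ bound the norms of the first two differentials of $G$ on $\mathbb{B}$. If $z\neq z'$ are points in $\mathbb{B}$ with $G(z)=G(z')$, then Taylor's formula gives
\[
L^{1-n}|\Delta(z)||z'-z|\leq|G'(z)(z'-z)|\leq L|z'-z|^2.
\]
So the balls of radii $|\Delta(z)|/(2L^n)\leq1/2$ around the points $z$ of a fiber $G^{-1}(\zeta)\cap\mathbb{B}$ are disjoint. Comparing volumes, we get
\[
\sum_{z\in G^{-1}(\zeta)\cap\mathbb{B}}|\Delta(z)|^{2n}\leq(4L^n)^{2n}.
\]
The real Jacobian of $G$ is $|\Delta|^2$, and $G$ maps $\mathbb{B}\cap\{|g|\leq t\}$ into a set of volume at most $Ct^{2c}$. By the area formula, the integral of $|\Delta|^{2n+2}$ over $\mathbb{B}\cap\{|g|\leq t\}$ is at most $e^{Cp(z_0)}t^{2c}$. Summing over balls centered at the points of a fine lattice gives the first estimate. The second follows by a dyadic decomposition in $|g|$.
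\end{proof}

The use of Jacobians for division with bounds, as in (b) below, goes back to \cite{BT} and \cite{BY86}. Part (c) is what allows us to handle small denominators.

\begin{proposition}\label{residue}
Let $\Delta$ be a minor of $g\in A^c$, and let $N=2n+3$.
\begin{itemize}
\item[(a)] For $i\geq1$, $\Delta^N$ annihilates $H_i(g;A)$ and every $H_i(g;\Ok_z)$.
\item[(b)] If $\varphi\in A$ vanishes on all sheets, then $\Delta^N\varphi\in(g)A$.
\item[(c)] There are $h_W\in A$, one for each sheet $W$, such that $h_WI(W)\subseteq(g)A$ and $\Delta^N$ is in the closure of $(g)A+\sum_Wh_WA$.
\end{itemize}
\end{proposition}

\begin{proof}
We may assume that $c\geq1$ and $\Delta\not\equiv0$. By \eqref{pointwise} and Lemma~\ref{sublevel}, the following holds in $L^1(e^{-Cp})$ as $\epsilon\to0$: the forms $\Delta^{N-1}U^\epsilon$ tend to $\Delta^{N-1}u$, the forms $\Delta^{N-1}R^\epsilon_j$ tend to $0$ for $j<c$, and the forms $\Delta^{N-1}R^\epsilon_c$ stay bounded. Hence
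\begin{equation}\label{mu}
\mu:=\Delta^{N-1}R^g=\Delta^{N-1}-\nabla(\Delta^{N-1}u)
\end{equation}
is a $\nabla$-closed element of $\Lambda^c\otimes\T^c$ with support in $\{g=0\}$. Its coefficients are measures with $\int e^{-Cp}d|\mu|<\infty$, and $[\mu]=\Delta^{N-1}$.

If $\varphi\in\Lambda^i\otimes A$ is a cycle and $i\geq1$, then $\mu\wedge\varphi=0$ for degree reasons. By \eqref{mu}, $\Delta^{N-1}\varphi$ is $\nabla$-exact, and by Lemma~\ref{dbar} it is a boundary in $\Lambda\otimes A$. The same argument applies to $\Ok_z$, using germs of currents and the Dolbeault lemma. This proves (a). In (b), the function $\Delta\varphi$ vanishes on the support of the measure $\mu$. Thus $\Delta\varphi\mu=0$, and the class $\Delta^N\varphi$ of this current is zero.

For (c), let $V$ be any union of sheets and put $\nu_V=\mathbf{1}_V\Delta\mu$. Near a point where $\Delta\neq0$, $\nu_V$ equals $\Delta\mu$ or $0$, so it is $\nabla$-closed there. Therefore
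\[
\nabla\big(\chi(|\Delta|^2/\epsilon)\nu_V\big)=-\debar\chi(|\Delta|^2/\epsilon)\wedge\nu_V.
\]
On compact sets the right-hand side is bounded by a constant times $\mathbf{1}_{\{0<|\Delta|^2\leq2\epsilon\}}|\mu|$, and so it tends to $0$. Hence $\nabla\nu_V=0$ in $\C^n$.

For each sheet $W$, let $h_W$ represent $[\nu_W]$. Since $I(W)$ annihilates the measure $\nu_W$, we have $h_WI(W)\subseteq(g)A$. Enumerate the sheets as $W_1,W_2,\ldots$ and let $V_j=\cup_{l>j}W_l$. Then
\[
\Delta\mu=\nu_{W_1}+\cdots+\nu_{W_j}+\nu_{V_j},
\]
and $\nu_{V_j}$ is a null sequence by dominated convergence. By Lemma~\ref{dbar} there are $r_j\to0$ in $A$ such that $\Delta^N-r_j\in h_{W_1}+\cdots+h_{W_j}+(g)A$.
\end{proof}

\medskip

Next we find the tuples to which Proposition~\ref{residue} will be applied. We need the following result, \cite[Theorem 3]{Ax}.

\smallskip
\noindent\textbf{Ax's theorem.} \emph{Let $K$ be a field of characteristic zero, and let $\Xi$ be a set of derivations of $K$ with field of constants $K_0$. Let $x_1,\ldots,x_{r}\in K$ be linearly independent over $\Q$ modulo $K_0$, and let $y_1,\ldots,y_{r}\in K^*$ satisfy $\xi y_j=y_j\,\xi x_j$ for all $\xi\in\Xi$. Then}
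\[
\trdeg_{K_0}K_0(x,y)\geq r+\operatorname{rank}(\xi x_j)_{\xi\in\Xi,\ j\leq r}.
\]

Let $n\geq 1$, let $P$ be a prime ideal of $E_\Gamma$, and let $K=\kappa(P)$ be the fraction field of $E_\Gamma/P$. Let $\rk P$ be the rank over $K$ of the matrix $(\partial f/\partial z_j)_{f\in P,\,j\leq n}$, where $f$ is differentiated as a function on $\C^n$. The maximal ideal of $(E_\Gamma)_P$ is generated by $\hgt P$ elements, so $\rk P\leq\hgt P$.

In the space $\Omega_{K/\C}$ of K\"ahler differentials, put $\omega_a=dy_a/y_a-i\,d\langle a,z\rangle$; this is additive in $a\in\Gamma$. Let $\Xi$ be the $K$-vector space of $\C$-derivations of $K$ that annihilate all $\omega_a$. Its elements are given by $\xi f=\sum v_j\partial f/\partial z_j$ for $f\in E_\Gamma$, where $v\in K^n$ is any vector for which this sum vanishes for all $f\in P$. Thus
\[
d:=\dim_K\Xi=n-\rk P.
\]
Let $K_0$ be the field of constants of $\Xi$, and put
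\[
\Gamma_0=\{a\in\Gamma;\ \langle a,z\rangle\in K_0\}=\{a\in\Gamma;\ y_a\in K_0\}.
\]
We say that $P$ is \emph{free} if $\Gamma_0=0$. Consequences of Ax's theorem of the following type are familiar from the study of atypical intersections, see, e.g., \cite{Kir}.

\begin{lemma}\label{axlemma}
\textup{(a)} If $P$ is free, then $\rk P=\hgt P$ and $K_0=\C$.

\textup{(b)} If $P$ is not free, choose linear coordinates over $\K$ such that $\Gamma_0$ spans $\K^m\times\{0\}$, where $m\geq1$. Let $E'=\C[z_1,\ldots,z_m][y_a;\ a\in\Gamma_0]$ and $P'=P\cap E'$. Then $\rk P'=m$ and $\hgt P'-m\geq\hgt P-\rk P$.
\end{lemma}

\begin{proof}
The group $\Gamma/\Gamma_0$ is torsion free. Let $a_1,\ldots,a_{r'}$ be a basis of a complement of $\Gamma_0$ in $\Gamma$. The $x_j=i\langle a_j,z\rangle$ are linearly independent over $\Q$ modulo $K_0$. Since $\Gamma$ spans $\K^n$, an element of $\Xi$ that annihilates all $x_j$ is zero. So Ax's theorem gives
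\begin{equation}\label{axineq}
\trdeg_{K_0}K\geq r'+d.
\end{equation}
If $P$ is free, then $r'$ is the rank $r$ of $\Gamma$, and
\[
n+r-\hgt P=\trdeg_\C K\geq\trdeg_{K_0}K\geq n+r-\rk P.
\]
Since $\rk P\leq\hgt P$, equality holds throughout, and (a) follows.

In (b), the field $K'=\kappa(P')$ is contained in $K_0$. By \eqref{axineq},
\[
\dim_K\Omega_{K/K'}=(n+r-\hgt P)-(m+r-r'-\hgt P')\geq r'+d,
\]
which is the stated inequality. A $K'$-derivation of $K$ that annihilates $\omega_{a_1},\ldots,\omega_{a_{r'}}$ belongs to $\Xi$. So these $r'$ forms span a subspace of codimension at most $d$ in $\Omega_{K/K'}$, and hence they are linearly independent there.

For $j\leq m$, the form $dz_j\in\Omega_{K/\C}$ is annihilated by $\Xi$. It is therefore a $K$-linear combination of $\omega_{a_1},\ldots,\omega_{a_{r'}}$ and the $\omega_a$ with $a\in\Gamma_0$. Passing to $\Omega_{K/K'}$, we see that $\omega_{a_1},\ldots,\omega_{a_{r'}}$ do not occur. Every derivation of $K'$ extends to $K$. So a $\C$-derivation of $K'$ that annihilates the $\omega_a$, $a\in\Gamma_0$, annihilates $z_1,\ldots,z_m$. This means that the space $\Xi$ of $P'$ is zero, i.e., that $\rk P'=m$.
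\end{proof}

By Lemma~\ref{axlemma}, each $P$ contains a tuple $g$ with a minor $\Delta\notin P$ such that:
\begin{itemize}
\item[(I)] if $P$ is free, then $g$ has $\hgt P$ entries;
\item[(II)] if $P$ is not free, then $g$ has $m\geq1$ entries and depends only on $z_1,\ldots,z_m$, in suitable coordinates.
\end{itemize}
We say that $(g,\Delta)$ is \emph{adapted} to $P$. In case (I), $g$ is a regular system of parameters of $(E_\Gamma)_P$, since its entries are linearly independent in $(P/P^2)\otimes K$. In case (II), $z_1$ is constant on each sheet.

\begin{proof}[Proof of Theorem \ref{dense}]
We use induction on $n$, the case $n=0$ being trivial. Let $\mathscr{J}$ be the set of proper closed ideals of $A$ that contain $\fa$, and assume that $\mathscr{J}\neq\emptyset$.

No $J\in\mathscr{J}$ contains a linear factor. Indeed, if $\ell=z_1-\gamma\in J$, then $J\cap A'$ is a closed ideal of $A'$ that contains the restrictions to $\{\ell=0\}$ of the elements of $\fa$. These restrictions form an ideal of $B'$ without common zeros, so $1\in J$ by the induction hypothesis.

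Consider all sheets $W$ of pairs $(g,\Delta)$, with $g$ a tuple in $E$, such that $I(W)\subseteq J$ for some $J\in\mathscr{J}$. The sheet $\C^n$ is one of them. Choose such $W$ and $J$ with the codimension $c_0$ of $W$ maximal. No linear factor, and hence no element of $S$, vanishes identically on $W$. Since $\fa$ has no common zero, we can clear a denominator and find an $f\in\fa\cap E$ with $f\notin I(W)$.

Let $\fp$ be a minimal prime over $J\cap E$ in $E$. Choose $\Gamma$ such that $E_\Gamma$ contains $f$ and the tuple defining $W$, and put $P=\fp\cap E_\Gamma$. The prime ideal $I(W)\cap E_\Gamma$ has rank, and hence height, at least $c_0$. It is strictly contained in $P$, since $f\in P$. Thus $\hgt P>c_0$.

Let $(g,\Delta)$ be adapted to $P$. The $g_j$ are nilpotent in the non-zero local ring $(E/(J\cap E))_\fp$. Choose a monomial $g^\alpha$ of maximal degree that is non-zero in this ring. There is an $F\in E\setminus\fp$ such that $Fg^\alpha g_j\in J$ for all $j$. The closed ideal
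\[
J_1=(J:Fg^\alpha)
\]
contains $J$ and $(g)A$. It does not contain $\Delta^N$, since $F\Delta^N$ is a unit in the local ring. By Proposition~\ref{residue}(c) there is a sheet $W'$ of $(g,\Delta)$ such that $h_{W'}\notin J_1$. Then $(J_1:h_{W'})$ belongs to $\mathscr{J}$ and contains $I(W')$.

In case (I), $W'$ has codimension $\hgt P>c_0$, contrary to the choice of $W$. In case (II), $I(W')$ contains a linear factor, which we have excluded. Hence $\mathscr{J}$ is empty.
\end{proof}

\section{Proof of Theorem \ref{division}}\label{proofdiv}

The ring $B$ is not Noetherian. However, dividing by a linear factor lowers the number of variables, and inverting all linear factors gives a union of Noetherian rings. This leads to a flatness criterion.

\begin{lemma}\label{criterion}
A $B$-module $\N$ is flat if it satisfies the following conditions.
\begin{itemize}
\item[(i)] Every linear factor $\ell$ is injective on $\N$, and $\N/\ell\N$ is flat over $B/\ell B$.
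\item[(ii)] $\Tor_i^{E_\Gamma}(\kappa(P),\N)=0$ for all $i\geq1$, all $\Gamma$, and all primes $P\subset E_\Gamma$ with $P\cap S=\emptyset$.
\end{itemize}
\end{lemma}

\begin{proof}
We first show that $S^{-1}\N$ is flat over the Noetherian ring $\mathcal{R}=S^{-1}E_\Gamma$. If not, there is a prime $P$ that is maximal among those for which $\Tor_i^{\mathcal{R}}(\mathcal{R}/P,S^{-1}\N)\neq0$ for some $i\geq1$. The module $\kappa(P)/(\mathcal{R}/P)$ is a union of modules with finite filtrations by quotients $\mathcal{R}/P_1$, $P_1\supsetneq P$, so its higher $\Tor$-modules vanish. Hence $\Tor_i^{\mathcal{R}}(\mathcal{R}/P,S^{-1}\N)$ embeds in $\Tor_i^{\mathcal{R}}(\kappa(P),S^{-1}\N)$, which is zero by (ii). This is a contradiction.

It follows that $S^{-1}\N$ is flat over the union $S^{-1}E=S^{-1}B$. Thus $\Tor^B_i(X,\N)=0$ for $i\geq1$ if $X$ is an $S^{-1}B$-module. If instead $\ell X=0$, then $\Tor_i^B(X,\N)=\Tor_i^{B/\ell B}(X,\N/\ell\N)=0$ by (i). Taking extensions and unions, we get the same vanishing for all $S$-torsion modules. For an arbitrary $X$, the kernel and the cokernel of $X\to S^{-1}X$ are $S$-torsion modules, and the lemma follows.
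\end{proof}

\begin{proof}[Proof of Theorem \ref{division}(a)]
We use induction on $n$. By \eqref{restrict}, the quotients of $\Ok_w$ and $A_\fm$ by a linear factor are either zero or the corresponding modules in $n-1$ variables. So both modules satisfy (i). To check (ii), let $P\cap S=\emptyset$ and let $(g,\Delta)$ be adapted to $P$.

In case (I), the Koszul complex of $g$ resolves $\kappa(P)$ over $(E_\Gamma)_P$, so $\Tor_i^{E_\Gamma}(\kappa(P),\N)=H_i(g;\N)_P$. Since $\Delta\notin P$, this vanishes for both modules by Proposition~\ref{residue}(a).

In case (II), regard $g$ as a map on $\C^m$. A zero where $\Delta\neq0$ is isolated, and the isolated points of an analytic set do not accumulate. Hence $(z_1-w_1)\Delta$ vanishes on $\{g=0\}$ near $w$. By the local Nullstellensatz, a power $F$ of this function satisfies
\begin{equation}\label{caseII}
F\in E_\Gamma\setminus P,\qquad F\in(g)\Ok_w.
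\end{equation}
Here $F\notin P$ because $z_1-w_1\in S$. Now $\Tor_i^{E_\Gamma}(\kappa(P),\Ok_w)$ is an $\Ok_w$-module on which the $g_j$ act as zero and $F$ acts invertibly, so it is zero. Thus $\Ok_w$ is flat over $B$.

The local homomorphism $B_\fm\to\Ok_w$ is then faithfully flat. Every ideal of $B_\fm$ is therefore the contraction of its extension, and so $B_\fm$ is Noetherian. For the same reason, \eqref{caseII} improves to
\begin{equation}\label{caseIIb}
F\in(g)B_\fm.
\end{equation}
The argument just given now shows that $\Tor_i^{E_\Gamma}(\kappa(P),A_\fm)=0$ in case (II). So $A_\fm$ is flat as well.
\end{proof}

To prove part (b) we need to know that the primes of $B_\fm$ have enough zeros. The first step of the next proof is a simple case of the Kummer-type finiteness results in \cite{Zil}.

\begin{lemma}\label{zeros}
Let $\fq\subseteq\fm$ be a prime ideal of $B$, with common zero set $Z(\fq)$. There is a $G\in B\setminus\fq$ such that $G\,I(Z(\fq))\subseteq\fq A$.
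\end{lemma}

\begin{proof}
The case $n=0$ is trivial. If $\fq$ contains a linear factor, the lemma follows from \eqref{restrict} by induction on $n$. So assume that $\fq\cap S=\emptyset$, and put $\fp=\fq\cap E$ and $P_\Gamma=\fq\cap E_\Gamma$. Every $P_\Gamma$ is free, since otherwise \eqref{caseIIb} would give $F\in\fq$. In particular, $\hgt P_\Gamma\leq n$.

\smallskip
\emph{Step 1: There is a $\Gamma$ such that $\fp$ is the radical of $P_\Gamma E$.}
Choose $\Gamma$ such that the height of $P=P_\Gamma$ is maximal. If $\Gamma'\supseteq\Gamma$, then $E_{\Gamma'}$ is a free $E_\Gamma$-module. By going-down, every prime containing $PE_{\Gamma'}$ has height at least $\hgt P$. Hence $P_{\Gamma'}$ is a minimal prime over $PE_{\Gamma'}$.

We claim that the number of minimal primes over $PE_{\Gamma'}$ is bounded independently of $\Gamma'$. Let $\mathbb{T}=\Hom(\Gamma,\C^*)$, and let $Y\subseteq\C^n\times\mathbb{T}$ be the regular part of the algebraic variety defined by $P$. Since $P$ is free, $y_a$ is non-constant on $Y$ for each $a\neq0$. It therefore vanishes along some boundary divisor of a smooth compactification of $Y$, and it has non-zero winding number along a small loop around this divisor. So the image of $\pi_1(Y)$ in $\pi_1(\mathbb{T})=\Hom(\Gamma,\Z)$ has finite index. The torus $\Hom(\Gamma',\C^*)$ is the product of a connected finite covering of $\mathbb{T}$ and another torus. The number of components of the preimage of $Y$ is thus at most this index, which proves the claim.

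If $\Gamma''\supseteq\Gamma'\supseteq\Gamma$, then contraction maps the minimal primes over $PE_{\Gamma''}$ onto those over $PE_{\Gamma'}$, by faithful flatness. Choose $\Gamma'$ such that their number is maximal. Then this map is bijective for all $\Gamma''\supseteq\Gamma'$, and so $P_{\Gamma''}$ is the only minimal prime over $P_{\Gamma'}E_{\Gamma''}$. Thus $\Gamma'$ has the required property.

\smallskip
\emph{Step 2: Generic zeros of $\fp$ are zeros of $\fq$.}
Take $\Gamma$ as in Step 1, and let $(g,\Delta)$ be adapted to $P=P_\Gamma$. Say that $\Delta$ is the minor in the variables $z_1,\ldots,z_c$. There is a $G_0\in E_\Gamma\setminus P$ with $G_0P\subseteq(g)E_\Gamma$. For $j>c$ there is a vector field
\[
\xi_j=\frac{\partial}{\partial z_j}+\sum_{l\leq c}\beta_{jl}\frac{\partial}{\partial z_l},\qquad \beta_{jl}\in E_\Gamma[1/\Delta],
\]
with $\xi_jg=0$. These fields induce a basis of the space $\Xi$ of derivations of $K=\kappa(P)$.

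Let $V\subseteq K^{n+1}$ be spanned by the vector $\mathbf{z}=(1,z_1,\ldots,z_n)$ and all its iterated derivatives under the $\xi_j$. Then $V$ is stable under the $\xi_j$, and so is its annihilator $V^\perp$. A derivative of a vector in the reduced echelon basis of $V^\perp$ vanishes at all pivots, and is therefore zero. Since $K_0=\C$, this basis lies in $\C^{n+1}$. Thus $P$ contains a space of affine functions of dimension $n+1-\dim V$. Let $G_1\in E_\Gamma\setminus P$ be the numerator of a minor of size $\dim V$ of the matrix formed by $\mathbf{z}$ and its iterated derivatives.

Let $z$ be a point where $g=0$ and $\Delta G_0G_1\neq0$, and let $W$ be the germ of the manifold $\{g=0\}$ at $z$. Then $P$ vanishes on $W$, and by Step 1 so does $\fp$. The $\xi_j$ are tangent to $W$ and $G_1(z)\neq0$, so the affine functions vanishing on $W$ form a space of dimension at most $n+1-\dim V$. Hence they all belong to $P$. Since $P\cap S=\emptyset$, no element of $S$ vanishes identically on $W$. Every element of $\fq$ has the form $f/q$ with $f\in\fp$ and $q\in S$, and so it vanishes on $W$. Thus $z\in Z(\fq)$.

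\smallskip
If $\varphi\in I(Z(\fq))$, then by Step 2 the function $G_0G_1\varphi$ vanishes on all sheets of $(g,\Delta)$. By Proposition~\ref{residue}(b) we can take $G=\Delta^NG_0G_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{division}(b)]
For a $B$-module $X$, consider the natural map
\[
\theta_X\colon X\otimes_BA_\fm\longrightarrow\Big(\prod_{z\in\C^n}X\otimes_B\Ok_z\Big)_\fm.
\]
We claim that $\theta_X$ is injective if $X$ is finitely generated. For $X=B^k/M$ this gives the theorem.

First let $X=B/\fq$, where $\fq\subseteq\fm$ is prime, and let $\varphi\in A$ represent an element of the kernel. There is an $F\in B\setminus\fm$ such that $F\varphi\in\fq\Ok_z$ for all $z$. Then $F\varphi$ vanishes on $Z(\fq)$, so $GF\varphi\in\fq A$ by Lemma~\ref{zeros}. Multiplication by $GF$ is injective on $B/\fq$, and by flatness also on $(B/\fq)\otimes_BA_\fm$. Hence $\varphi$ represents zero.

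Next let $X=B/\fa$, where $\fa B_\fm=\fq B_\fm$ for a prime $\fq\subseteq\fm$. The surjection $B/\fa\to B/\fq$ induces an isomorphism between the sources of $\theta_{B/\fa}$ and $\theta_{B/\fq}$, so $\theta_X$ is injective. It is trivially injective if $X_\fm=0$.

In general, since $B_\fm$ is Noetherian, $X_\fm$ has a finite filtration with quotients of the form $B_\fm/\fq B_\fm$. Lifting generators to $X$, we get a finite filtration of $X$ whose quotients are of the two kinds just considered. The source and the target of $\theta_X$ are exact functors of $X$ by part (a). So injectivity is preserved by extensions, and the claim follows.
\end{proof}

\section{Proof of Theorem \ref{generic}}\label{proofgeneric}

Let $\Pi=\prod_z\Ok_z$ and $Q=\Pi/A$. Let $\Delta$ be a minor of $g\in A^c$. After inverting $\Delta$, Proposition~\ref{residue}(a) shows that $H_i(g;A)$ and $H_i(g;\Pi)$ vanish for $i\geq1$, and Proposition~\ref{residue}(b) shows that $H_0(g;A)\to H_0(g;\Pi)$ is injective. Thus
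\begin{equation}\label{koszulQ}
H_i(g;A)[1/\Delta]=H_i(g;Q)[1/\Delta]=0,\qquad i\geq1.
\end{equation}
This will handle the primes with $\rk P=\hgt P$. For the other primes we use the following lemma.

\begin{lemma}\label{almostall}
Let $P\subset E_\Gamma$ be a prime with $\rk P<\hgt P$. There is an $F\in E_\Gamma\setminus P$ such that, for almost every $\tau$, a power of $F^\tau$ belongs to $P^\tau A$.
\end{lemma}

\begin{proof}
By Lemma~\ref{axlemma}, $P$ is not free and $\hgt P'\geq m+1$. Write $z'=(z_1,\ldots,z_m)$, let $a_1,\ldots,a_{r_0}$ be a basis of $\Gamma_0$, and write $\tau(a_j)=e^{it_j}$. For $f\in E'$, the function $f^\tau(z')$ is an exponential polynomial in $(z',t)$. Differentiation in the variables $(z',t)$ gives a basis of the derivations of $E'$. By the Jacobian criterion there are $g_1,\ldots,g_{m+1}\in P'$ and $F\in E'\setminus P'$ such that $F^\tau(z')$ is a minor of $g^\tau(z')$ in the variables $(z',t)$.

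Put $N'=2(m+r_0)+2$. By Lemma~\ref{sublevel} in $\C^{m+r_0}$ and Fubini's theorem, for almost every $t$ there is a $C$ such that
\begin{equation}\label{fubini}
\int_{\C^m}|F^\tau|^{N'}|g^\tau|^{-2m-1}e^{-Cp}<\infty.
\end{equation}
Since $\Gamma_0$ is a direct summand of $\Gamma$, this holds for almost every $\tau$. Fix such a $\tau$ and drop it from the notation. We claim that
\begin{equation}\label{loj}
|F|^{N'}\leq e^{Cp}|g|.
\end{equation}
This is clear where $|F|\leq|g|$, so by continuity it suffices to consider a point $z'$ with $0<|g(z')|\leq|F(z')|$. Let $L=e^{Cp(z')}$ bound $g$, $dg$, and $dF$ on the unit ball around $z'$. On the ball of radius $|g(z')|/(2L)$ around $z'$ we have $|F|\geq|F(z')|/2$ and $|g|\leq2|g(z')|$. Restricting the integral \eqref{fubini} to this ball gives \eqref{loj}.

Now regard $F$ and $g$ as functions on $\C^n$, and let $h=F^{(2m+3)N'}$. By \eqref{pointwise} and \eqref{loj}, we have $|hu|\leq e^{Cp}$ and $hR^\epsilon\to0$ locally uniformly. So $h=\nabla(hu)$, and $h\in(g)A$ by Lemma~\ref{dbar}.
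\end{proof}

For an $A$-module $\N$, let $\N^\tau$ be the $E_\Gamma$-module on which $f$ acts as multiplication by $f^\tau$. We claim that for every finitely generated $E_\Gamma$-module $X$ and almost every $\tau$,
\begin{equation}\label{tor}
\Tor_i^{E_\Gamma}(X,A^\tau)=\Tor_i^{E_\Gamma}(X,Q^\tau)=0,\qquad i\geq1.
\end{equation}
By Noetherian induction we may assume that $X=E_\Gamma/P$ with $P$ prime, and that the claim holds for $X/FX$ whenever $F\notin P$. For each such $F$, the sequence
\[
0\to X\stackrel{F}{\longrightarrow}X\to X/FX\to0
\]
shows that $F$ is injective on the modules in \eqref{tor} for almost every $\tau$. It is therefore enough to find one $F\notin P$ such that, for almost every $\tau$, these modules vanish when $F$ is inverted.

If $\rk P<\hgt P$, take $F$ from Lemma~\ref{almostall}. The modules in \eqref{tor} are $A$-modules annihilated by $P^\tau$, and hence by a power of $F^\tau$. If $\rk P=\hgt P=c$, choose $g_1,\ldots,g_c\in P$ with a minor $\Delta\notin P$, and a $G_0\notin P$ with $G_0P\subseteq(g)E_\Gamma$. Put $F=\Delta G_0$. The Koszul complex of $g$ resolves $X[1/F]$ over $E_\Gamma[1/F]$, and $\Delta^\tau$ is a minor of $g^\tau$. So \eqref{koszulQ} gives the required vanishing for every $\tau$. This proves \eqref{tor}.

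Finally, let $X$ be the quotient of $E_\Gamma^k$ by the rows of $f$, and take $\tau$ such that \eqref{tor} holds. Since $\Tor_1^{E_\Gamma}(X,Q^\tau)=0$, the map $A^k/MA\to\Pi^k/M\Pi$ is injective. Since $M$ is finitely generated, $M\Pi=\prod_zM\Ok_z$, and (a) follows.

By (a), the transpose $\psi\mapsto\psi f^\tau$ of $f^\tau(D)$ has weakly closed range. A continuous linear map between Fr\'echet spaces with this property has closed range, \cite{DS}. The range of $f^\tau(D)$ is thus the annihilator of $\{\psi\in A^{k'};\ \psi f^\tau=0\}$. Since $\Tor_1^{E_\Gamma}(X,A^\tau)=0$, this $A$-module is generated by the rows of $b^\tau$, and (b) follows. \qed

\end{document}
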